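# The hexagonal circle packing is strongly solid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove L. Fejes Tóth's conjecture that the hexagonal packing of equal disks remains solid when one disk is removed. We also describe all packings of $n$ disks on any large flat torus whose density is at least $\frac{n}{n+1}\cdot\frac{\pi}{\sqrt{12}}$. This proves the Density Gap Conjecture of Connelly and Dickinson for all large $n$, and a conjecture of Connelly, Funkhouser, Kuperberg and Solomonides on the square torus. The proofs use no computer calculation.

## 1. Introduction

A packing of disks is *solid* if no finite set of its disks can be rearranged to give a packing not congruent to the original. L. Fejes Tóth showed that the hexagonal packing is solid. He conjectured that it is *strongly solid*, meaning that it stays solid after one disk is removed ([FT1, FT2]; see [CD, Conjecture 1]). Bárány and Dolbilin [BD] treated rearrangements in which every disk moves only a small distance. A. Bezdek [Be] proved the hyperbolic analogue for the incircles of the tilings $\{p,3\}$ with $p\ge8$. To my knowledge the Euclidean conjecture has remained open.

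This conjecture is a main motivation for studying packings on flat tori. Connelly and Dickinson [CD] formulated a Density Gap Conjecture for the triangular torus which implies it, and verified their bound for certain contact graphs made of rhombi and triangles. Optimal packings were determined for $n\le6$ on the triangular torus [DGKX], and for $n\le4$ on every flat torus [BDEKS], by enumerating contact graphs. For the square torus, [CFKS] conjectured that the density always falls short of $\pi/\sqrt{12}$ by at least $c/n$, and proved this for rigid grid-like packings.

We identify a packing of disks of diameter 1 with its set of centres. Put $\zeta=e^{i\pi/3}$ and $\Lambda=\mathbb Z+\mathbb Z\zeta$.

**Theorem 1.** *Suppose a packing $X$ is obtained from $\Lambda$ by deleting $m+1$ points and inserting $m$ points. Then $X$ is $\Lambda$ with one point removed.*

A packing is *saturated* if every point of the plane is at distance less than 1 from it. Write $[P]$ for the area of $P$ divided by $\sqrt3/4$. The *excess* of a triangle is $e(T)=[T]-1$. The excess $E$ of a saturated packing is the sum of $e(T)$ over a Delaunay triangulation. Every term is nonnegative (see §2), and $E=0$ only for congruent copies of $\Lambda$.

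**Theorem 2.** *Every saturated packing of the plane not congruent to $\Lambda$ has $E>2$.*

Theorem 1 follows. Saturate $X$ by adding $j\ge0$ points. Counting triangles in a large lattice hexagon gives $E=2-2j$. Theorem 2 excludes $j=0$. Hence $j=1$, $E=0$, and the saturated packing is $\Lambda$.

**Theorem 3.** *For every $\eta>0$ there is $L$ with the following property. Let $n$ disks of diameter 1 be packed with density at least $\frac n{n+1}\frac\pi{\sqrt{12}}$ on a flat torus with no closed geodesic shorter than $L$. Then either the packing is hexagonal with one disk removed, or its centres are the vertices of a triangulation with all edge lengths in $[1,1+\eta]$.*

**Corollary 4.**

(a) *For all sufficiently large $n$ not of the form $a^2+ab+b^2$, every packing of $n$ equal disks on the triangular torus has density at most $\frac n{n+1}\frac\pi{\sqrt{12}}$. Equality holds only for a hexagonal packing with one disk removed.*

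(b) *There is $c>0$ such that, for every $n$, every packing of $n$ equal disks on the square torus has density at most $\frac\pi{\sqrt{12}}-\frac cn$.*

Part (a) contains [CD, Conjecture 2] for large $n$. The threshold comes from compactness, so the remaining finitely many $n$ are not settled here. Part (b) is the conjecture of [CFKS].

**Method.** We round the edges of the Delaunay triangulation to a randomly rotated set of six directions. The excess bounds the expected number of edges that cannot be rounded. If $E\le2$, some rotation therefore leaves at most two defects, and we exclude each possibility.

The excess of Delaunay triangles is used as in the proof of Thue's theorem in [CW]. The angular radius $\arccos(\ell/2)-30^\circ$ is borrowed from Hales [H]. The quantity $b(P)$ below is a discrete form of the Burgers vector of crystallography.

## 2. Edges, labels and holes

Fix a saturated packing $X$ and a Delaunay triangulation. Angles are real numbers, so $30^\circ$ means $\pi/6$.

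Every circumradius is less than 1. Hence all sides lie in $[1,2)$ and all angles in $(30^\circ,120^\circ)$. The largest angle of a triangle lies in $[60^\circ,120^\circ)$, so $e(T)\ge0$, with equality only for the unit equilateral triangle. The two angles opposite an edge sum to at most $180^\circ$.

For an edge of length $\ell$ put $\varepsilon=\ell-1$ and $x=\ell^2-1$. Define $u\in[0,2]$ by
$$x=1-2\cos(60^\circ+30^\circ u)\quad\text{if }\ell\le\sqrt3,\qquad u=2\quad\text{otherwise.}$$
In the first case $\ell=2\sin(30^\circ+15^\circ u)$. Call the edge *short* if $\ell\le\sqrt2$, and *long* otherwise. Put
$$k=2/\sqrt3-1=0.15470\ldots,\qquad \rho=\pi\sqrt3/12=0.45344\ldots$$
Differentiation and convexity give three facts:

* $u$ is a nondecreasing function of $x$, with Lipschitz constant $2\sqrt3/\pi<1.103$;
* $\varepsilon\le\rho u$ if $\ell\le\sqrt3$;
* $x\le u$ and $\varepsilon\ge0.414u$ for short edges.

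Finally put $w=30^\circ-15^\circ u$.

**Lemma 5.** *Let an angle $\alpha$ of a triangle lie between sides with parameters $w_1,w_2$, opposite a side with parameter $u_0$. Then $w_1+w_2\le\alpha\le60^\circ+30^\circ u_0$.*

*Proof.* The upper bound follows from $\ell_0^2\ge2\ell_1\ell_2(1-\cos\alpha)\ge2-2\cos\alpha$ and $\alpha<120^\circ$.

If some $w_i$ is zero, the lower bound follows from $\alpha>30^\circ$. Otherwise put $\sigma_i=30^\circ+2w_i\le90^\circ$, and write $\sigma_1=s+d$, $\sigma_2=s-d$. Then
$$|\ell_1e^{iw_1}-\ell_2e^{-iw_2}|^2=|e^{i\sigma_1}-e^{-i\sigma_2}-i|^2=1+4\sin s\,(\sin s-\cos d)\le1,$$
since $s+|d|\le90^\circ$. So $\alpha<w_1+w_2$ would force $\ell_0<1$. ∎

**Labels.** The *sector* of an oriented edge consists of the directions at angle less than $w$ from it. By Lemma 5, the edges leaving a vertex have disjoint sectors.

Choose $\varphi$ uniformly in $[0,60^\circ)$, and call $\varphi+60^\circ j$ the *reference directions*. A bar denotes the mean over $\varphi$, and null sets of $\varphi$ are ignored. An oriented edge has *label* $\zeta^j$ if its sector contains $\varphi+60^\circ j$. Its *deviation* $\theta\in(-30^\circ,30^\circ)$ is then its direction minus $\varphi+60^\circ j$. Reversing an edge negates its label. An edge is unlabelled with probability $u/2$, and labelled edges are shorter than $\sqrt3$.

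A *polygon* with $N$ sides means $N-2$ triangles of the triangulation glued along edges in a tree pattern. It is *labelled* if its $N$ sides are. If the two sides leaving a corner have labels $m$ steps apart, measured through the polygon, we call it an *$m$-corner*. Then $m\ge1$, and the true angle is $60^\circ m$ plus a difference of two deviations. Summing over the corners gives
$$\textstyle\sum m=3(N-2).$$

Let $b(P)$ be the sum of the labels counterclockwise around $P$. Call $P$ *closed* if $b(P)=0$. A labelled triangle has three 1-corners and is closed. A labelled quadrilateral either has corners $(1,2,1,2)$ and is closed, or has corners $(1,1,2,2)$ or $(1,1,1,3)$ and $|b|=1$.

A *gap* at a corner of a triangle is a reference direction inside that corner lying in neither side's sector. The mean number of gaps at the corner is $(\alpha-w_1-w_2)/60^\circ$. Modulo $180^\circ$, the three corners partition all directions. Hence **a triangle has as many gaps as unlabelled sides.**

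**Holes.** Glue triangles along all long edges. A resulting cluster of at least three triangles is a *hole*. Its long edges are its *chords*, and its short edges are its *sides*. Every edge that is not a chord is *ordinary*. A triangle outside the holes has at most one long side.

Let $U(\varphi)$ be the number of unlabelled ordinary edges. For a triangle $T$ outside the holes, fix a longest side. Let $J_T(\varphi)$ be the number of gaps at the two ends of that side, plus the number of unlabelled edges among the other two sides. Put
$$J=\sum_TJ_T+\#\{\text{unlabelled sides of holes}\}.$$
If $J_T=0$, then either $T$ is labelled, or only its longest side is unlabelled and the opposite corner is a 2-corner. Two triangles of the latter kind, glued along their unlabelled side, form a closed quadrilateral.

The *cost* of an ordinary edge is $2ku$, plus $0.15x$ if it is a side of a hole. We use two estimates repeatedly.

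**(C1)** An ordinary edge shorter than $\sqrt3$ has $2ku\ge0.682\,\varepsilon$. A side of a hole costs at least $0.98\,\varepsilon$.

**(C2)** If $j$ triangles at a vertex have total angle $60^\circ j+\delta$ there, then by Lemma 5 their opposite edges satisfy $2k\sum u\ge0.59\,\delta^+$. The five edges opposite a vertex of degree five satisfy $2k\sum u\ge4k>0.618$.

## 3. The area inequality

**Proposition 6.** *If $E\le2$, every hole is a pentagon, hexagon or heptagon. With $c(H)=0.836,\ 1.364,\ 1.891$ respectively,*
$$E\ \ge\ \sum_Hc(H)+0.075\,\bar J+(\text{total cost of the ordinary edges}).\tag{1}$$
*The total cost is at least $4k\,\bar U$.*

*Proof.* **Triangles outside holes.** Let $\gamma$ be the largest angle of $T$, and $u_0$ the parameter of the opposite side. For the other two sides put
$$p=\ell_1\ell_2,\qquad s=x_1+x_2,\qquad S=u_1+u_2.$$
Then $0.9S\le s\le S$ and $p\ge1+0.414S$. Also put
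$$G=\tfrac2{\sqrt3}\sin\gamma,\qquad y=\frac{\gamma-60^\circ}{30^\circ},\qquad \Delta=u_0-y.$$
We have $e(T)=pG-1$, and the mean counts in §2 give $\bar J_T=\Delta/2+3S/4$. By the law of cosines and the Lipschitz bound,
$$0\le\Delta\le1.103\,\bigl(s-2(p-1)\cos\gamma\bigr).$$
Therefore
$$F(T):=e(T)-k(u_0+S)-0.075\,\bar J_T\ \ge\ \Phi(\gamma)+S\,\Psi(\gamma),$$
where
$$\Phi=G-1-ky,\qquad\Psi=0.414\,(G+0.424\cos\gamma)-0.423.$$

Both functions are concave on $[60^\circ,120^\circ]$, and $\Phi(60^\circ)=\Phi(90^\circ)=0$. Evaluating at endpoints gives
$$\Psi\ge0.078\text{ on }[60^\circ,80^\circ],\qquad\Psi\ge0.055\text{ on }[60^\circ,90^\circ],\qquad\Psi\ge-0.032\text{ on }[60^\circ,109.5^\circ].$$
In particular $F(T)\ge0$ if $T$ is not obtuse.

Suppose $\gamma=90^\circ+t$ with $t>0$. Then $T$ forms a cluster with one other triangle $T'$, whose largest angle is $90^\circ-t'$, with $t\le t'\le30^\circ$. We show $F(T)+F(T')\ge0$. Their common side satisfies
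$$2+s+2p\sin t=\ell^2=2+s'-2p'\sin t'\le4-4\sin t'.$$
Hence $\sin t\le1/3$ and $t<0.34$. Moreover
$$S'\ge0.9S+2\sin t+2(1+0.414S')\sin t'.$$
Since $\sin z\ge3z/\pi$ on $[0,30^\circ]$, this gives
$$S'\ge0.9S+\frac{1.9(t+t')}{1-0.79t'}.$$
Put $\kappa=1.9\Psi(90^\circ-t')/(1-0.79t')$. Using $0.9\cdot0.055>0.032$, we obtain
$$F(T)+F(T')\ge\kappa(t+t')+0.295(t'-t)-0.5774(t^2+t'^2).$$
The right side is nonnegative in each of three ranges:

* If $t'\le10^\circ$, then $\kappa\ge0.1045\ge0.5774t'$.
* If $10^\circ\le t'\le0.35$, then $\kappa\ge0.1482/(1-0.79t')\ge0.5774t'$.
* If $t'\ge0.35$, then $\kappa\ge0.204$. Write $t^2+t'^2=2t^2+(t+t')(t'-t)$, and use $0.5774t\le\kappa$ and $0.5774(t+t')\le\kappa+0.295$.

So every cluster of one or two triangles has $\sum F\ge0$.

**Triangles in holes.** Say that a triangle has *type $j$* if it has $j$ long sides. For a long edge put $\xi=\ell^2-2\in(0,2)$.

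A type 1 triangle with an obtuse angle $90^\circ+t$ receives the amount $k\mu^2$, where $\mu=2\sin t$, from its neighbour across the long side. That neighbour has type 2 or 3. If $\alpha$ is the neighbour's angle opposite the common side, then
$$\mu\le\min(1,\ \xi,\ 2\cos\alpha).$$
We claim that after these transfers a triangle of type 1, 2 or 3 has excess at least $k$, $0.5275$ or $1$ respectively, plus $0.37x$ for each short side. We use Heron's formula $3[T]^2=2\sum_{i<j}\ell_i^2\ell_j^2-\sum\ell_i^4$.

*Type 1.* If $T$ is obtuse, then $e(T)\ge(G-1)+(p-1)\ge k-k\mu^2+0.414s$. Otherwise, shortening the long side to $\sqrt2$ decreases the area, so
$$3[T]^2\ge4+4s-(x_1-x_2)^2\ge3(1+k+0.37s)^2.$$
The last inequality holds at the four vertices of $[0,1]^2$, and hence throughout by concavity.

*Type 2.* Let the long sides have parameters $\xi+d$ and $\xi$, with $d\ge0$, and let the short side have length $\ell$ and parameter $x$. The transfer across the longest side, if there is one, has
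$$\mu\le2\cos\alpha=\frac{\ell-d/\ell}{\sqrt{2+\xi}}\le\frac{2-d}2,\qquad\text{so}\qquad\mu^2\le\mu(\xi+d)\le\xi+\frac{d(2-d)}2.$$
The other transfer has $\mu^2\le\xi$. If $D\le2k$ is the total paid, then
$$3[T]^2\ge7+4\xi+d(2-d)+5x\ge7+\frac{2D}k+5x\ge3\left(\sqrt{7/3}+D+0.37x\right)^2.$$
The last step uses $2\sqrt{21}+3(D+0.37x)<11.3$.

*Type 3.* With total payment $D\le3k$,
$$3[T]^2\ge12+\sum\xi_i(4-\xi_i)\ge12+3D/k\ge3(2+D)^2.$$

This proves the claim. A cycle of adjacent triangles has length at least four, since no vertex has degree three. A hole that is infinite or contains a cycle would thus have excess at least $4\cdot0.5275>2$. So each hole is a finite tree of triangles, with two more of type 1 than of type 3.

If it has $j$ triangles, the constants in the claim sum to at least $2k+0.5275(j-2)$. This forces $j\le5$ and gives the values $c(H)$. Finally, each side of a hole satisfies
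$$0.37x\ge ku+0.075\,u/2+0.15x.$$
Summing over all clusters proves (1). ∎

## 4. The packing at infinity

In §§4–6 we assume $0<E\le2$ and derive a contradiction.

**Lemma 7.** *There is an orientation-preserving homeomorphism $f$ between neighbourhoods of infinity, mapping triangles affinely onto the unit triangles of $\Lambda$, with the following properties.*

(a) *If $f(\Gamma)$ is a large lattice hexagon, then $\Gamma$ encloses one vertex fewer, and two triangles fewer, than $f(\Gamma)$.*

(b) *Suppose $f$ maps the two ends of a bi-infinite polygonal path with vertices in $X$ onto the two ends of a lattice line. If the path has one segment fewer than the line between corresponding distant vertices, then its segments satisfy $\sum(\ell-1)\ge1$.*

For Theorem 1 this lemma is immediate, with $f$ the identity. In general we use the rigidity estimate of [FJM]. On a bounded Lipschitz domain, every map $v\in W^{1,2}$ admits a rotation $O$ with
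$$\|\nabla v-O\|_2\le C\,\|\operatorname{dist}(\nabla v,SO(2))\|_2,$$
and $C$ is unchanged when the domain is dilated.

*Proof.* By (1), $\sum u<\infty$. Fix $\varphi$ for which only finitely many edges are unlabelled. On each distant triangle let $K$ be the linear map taking its edges to their labels. Locally $K$ is the gradient of a continuous map. The function $q=\operatorname{dist}(K,SO(2))$ is at most $C(u_0+u_1+u_2)$ on each triangle. So it is integrable and tends to zero at infinity.

Cover the annulus $R<|z|<2R$ by two overlapping simply connected sectors and apply the rigidity estimate to each. This gives a rotation $O$, depending on $R$, such that the integral of $|K-O|^2+q$ over the annulus tends to zero. Hence there are circles $C_r=\{|z|=r\}$, with $r\to\infty$, on which
$$r\oint(|K-O|^2+q)\,ds\to0,\qquad\text{and therefore}\qquad\oint|K-O|\,ds\to0.$$
The period of $K$ around $C_r$ lies in $\Lambda$ and tends to zero, so it vanishes. Thus $K=\nabla f$ near infinity.

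On $C_r$ write $f(z)=O(z+v(z))+c_r$, with $v=0$ at one point. Let $v'$ be the arclength derivative. Then $\sup|v|\le\oint|v'|\,ds\to0$. Since $|f(z)|\le(1+o(1))|z|$, we have $c_r=o(r)$. So $f(C_r)$ winds once around every point of modulus at most $r/2$. As $f$ preserves orientation, counting preimages by winding numbers shows that it is a homeomorphism between neighbourhoods of infinity.

Let $\tau$ and $\nu$ be the unit tangent and outer normal of $C_r$. The area enclosed by $f(C_r)$ is
$$\pi r^2+\oint v\cdot\nu\,ds+o(1)=\pi r^2+r\oint\tau\cdot v'\,ds+o(1).$$
Since $|\tau+v'|=|K\tau|$ differs from 1 by at most $q$, we have $|\tau\cdot v'|\le C(q+|v'|^2)$. So this area is $\pi r^2+o(1)$.

Now suppose $\Gamma$ encloses $j$ vertices fewer than $f(\Gamma)$, and hence $2j$ triangles fewer. Comparing areas triangle by triangle shows that the same area equals $\pi r^2-\frac{\sqrt3}4(E-2j)+o(1)$. Thus $E=2j$, so $j=1$. This proves (a).

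For (b), the two ends of the line meet $f(C_r)$ at points $a,a'$, whose preimages are at distance $|a-a'|+o(1)$. The path between these preimages has length at most $|a-a'|-1+\sum(\ell-1)$. ∎

For almost every $\varphi$, all distant triangles are labelled. Their labels then agree with the increments of $f$, once $f$ is multiplied by a suitable sixth root of unity.

## 5. Configurations with one or two defects

A *decomposition* is a partition of the triangulation into labelled polygons, all but finitely many of which are triangles. Summing labels around a large $\Gamma$ shows that every decomposition has $\sum b(P)=0$. Call a labelled hexagon *round* if all its corners are 2-corners.

**Lemma 8.** *Suppose every polygon of a decomposition other than $P$ is closed and has at most five sides, and $P$ has $N\le7$ sides. Then $P$ is a round hexagon, or a heptagon with distinct vertices and a 1-corner.*

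*Proof.* The polygon $P$ is also closed, so the labels are the increments of a map $X\to\Lambda$. Each polygon maps to a closed lattice walk. By Lemma 7(a), the signed areas of these walks, in our units, exceed the numbers of triangles in the polygons by 2 in total.

A simple walk of length $N$ around $i$ lattice points encloses area $N-2+2i$. If $i\ge1$, it has a vertex on each of the six lattice rays from an interior point. So $N\ge6$, with equality only for the regular hexagon. A non-simple walk of length $N\le7$ splits into closed walks of length at most five, and has area at most $N-4$.

Thus the walk of $P$ is simple, positively oriented, and surrounds a lattice point. A heptagon without a 1-corner has corners $(2,2,2,2,2,2,3)$ and is not closed. ∎

### 5.1. Corners of holes

**Lemma 9.** *Let $MP$ and $MP'$ be consecutive sides of a hole, with interior angle $\alpha$ and parameters $u,u'$.*

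(a) *If $\alpha<180^\circ$, then $|PP'|\ge\sqrt2$ and $\alpha\ge60^\circ$. In a pentagonal hole all angles are less than $240^\circ$, and all diagonals are at least $\sqrt2$.*

(b) *Suppose $M$ is a 1-corner and six ordinary edges at $M$ are labelled. Then*
$$|PP'|-1\le\rho\Bigl(\sum_{\text{six edges}}u+\frac{u+u'}2\Bigr).$$

(c) *If a labelled pentagonal hole has two adjacent 1-corners, its sides cost at least $0.4$.*

*Proof.* (a) If $|PP'|<\sqrt2$, the closed disk with diameter $PP'$ contains no other point of $X$, so $PP'$ is an edge. The triangle $MPP'$ has circumradius less than 1, so it contains no other point of $X$. It is therefore a triangle of the triangulation with no long side. This contradicts its lying in a hole. So $PP'$ is a longest side of $MPP'$, and $\alpha\ge60^\circ$.

A pentagonal hole is a fan of three triangles. At the apex of the fan the outer angles are acute and the middle one is at most $60^\circ$. Every other corner contains at most two triangles. So all angles are less than $240^\circ$. The diagonal across an angle in $[180^\circ,240^\circ)$ is at least $\sqrt3$.

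(b) Disjointness of sectors gives $\alpha\le60^\circ+30^\circ\sum_{\text{other four}}u+15^\circ(u+u')$. Also
$$|PP'|\le2\sin(\alpha/2)+\varepsilon+\varepsilon'\le1+\tfrac{\sqrt3}2(\alpha-60^\circ)+\rho(u+u').$$

(c) The two angles are at least $60^\circ$ and sum to less than $180^\circ$. Write them as $90^\circ-a\pm d$, with $a>0$ and $a+|d|\le30^\circ$. Let $\ell$ be the length of the side between them.

If the two neighbouring sides are shortened to length 1, their free ends are at squared distance
$$\ell^2-4\ell\sin a\cos d+4\sin^2a\le\ell^2.$$
By (a), the three sides therefore have $\sum\varepsilon\ge\sqrt2-1$. Apply (C1). ∎

### 5.2. Two defects

Suppose a decomposition has exactly two polygons that are not triangles, each a quadrilateral or a pentagonal hole. If both are pentagons, suppose neither has adjacent 1-corners. By Lemma 8, neither polygon is closed.

Each pentagon has a 1-corner $M$ whose neighbours $P,P'$ are not 1-corners. It has some 1-corner because $\sum m=9$, so we need only check the case in which the other polygon is a quadrilateral. Then $|b|=1$. Suppose every 1-corner has a neighbouring 1-corner. The three labels at two adjacent 1-corners cancel. The other two labels have a unit sum, so they meet at a 1-corner or a 5-corner. Either way the corners are $(1,1,1,1,5)$, contrary to Lemma 9(a).

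Cut off $M$ by a *virtual edge* $PP'$, drawn as a curve inside the pentagon. Label it so that $PMP'$ has three 1-corners. Its length means the distance $|PP'|$.

We now have triangles and two quadrilaterals. Multiply all labels, and $f$, by a root of unity so that the quadrilaterals have $b=\pm1$. Call edges labelled $\pm1$ *horizontal*, and corners with $m\ge2$ *wide*.

**Lemma 10.** *The horizontal edges partition $X$ into bi-infinite paths $R_j$, $j\in\mathbb Z$, and every face lies between two consecutive ones. These rows can be numbered so that:*

* *one quadrilateral lies between $R_0$ and $R_1$, with its wide corners on $R_1$;*
* *the other lies between $R_0$ and $R_{-1}$, with its wide corners on $R_{-1}$;*
* *the edges of $R_0$ satisfy $\sum(\ell-1)\ge1$.*

*Proof.* The quadrilateral with $b=-1$ has labels $(1,\zeta^2,-1,\zeta^4)$ or $(-1,-1,\zeta^5,\zeta)$. The other has the negatives of one of these lists. So the imaginary parts of the labels, divided by $\sqrt3/2$, are the increments of an integer height function. Every face spans two consecutive heights. The wide corners are at the top when $b=-1$ and at the bottom when $b=1$.

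No corner skips a horizontal label. So each vertex has one outgoing and one incoming edge labelled 1. All these edges, including virtual ones, have positive component in one reference direction, so they form no cycle. Comparison with $f$ at infinity shows that there is exactly one path at each height.

Orient the other edges upward. A triangle pointing up has left side $\zeta$ and right side $\zeta^2$, and a triangle pointing down has these reversed. Contracting a horizontal side at a wide corner turns a quadrilateral into one of these triangles. After this contraction the two kinds alternate along each strip, as in $\Lambda$.

Let $d_j$ be the number of vertices that $R_j$ lacks compared with its lattice line. Then $d_{j+1}-d_j$ is the sum of $b$ over the quadrilaterals between $R_j$ and $R_{j+1}$. Also $d_j=0$ for large $|j|$, and $\sum d_j=1$ by Lemma 7(a). So exactly one $d_j$ is nonzero, and it equals 1. Number this row $R_0$ and apply Lemma 7(b). ∎

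We draw two consequences.

**(R1)** *The real edges of $R_0$, together with the six labelled edges at each vertex $M$ cut off by a virtual edge of $R_0$, cost at least $0.63$.*

Such an $M$ lies on $R_{\pm1}$ and is the apex of a triangle based on $R_0$, so all corners at $M$ are 1-corners. Its six edges are real. Indeed, a virtual one would be a horizontal edge of a second pentagon on $R_{\pm1}$, and that pentagon would have adjacent 1-corners. If there are two such vertices $M$, they lie on opposite sides of $R_0$. So all the edges listed are distinct.

Lemmas 10 and 9(b) give $\sum^*u\ge1/\rho$ over these edges, where the sides $MP,MP'$ have weight $3/2$ and the others have weight 1. An ordinary edge costs at least $0.309u$, and a side of a hole at least $0.444u$. So the total is at least $0.29/\rho>0.63$.

**(R2)** *A quadrilateral of the original decomposition has a wide corner $Z$ of degree five, with exactly one neighbour on $R_0$. The five edges opposite $Z$ are ordinary, are not in $R_0$, and cost at least $0.618$.*

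For corners $(1,1,2,2)$, take the wide corner not on the diagonal. For corners $(1,1,1,3)$, take the 3-corner; the diagonal ends there, since the angle exceeds $120^\circ$. This vertex is not on a pentagon, because the only possible such vertex on its row is $M$, which has two neighbours on $R_0$. Now apply (C2).

### 5.3. One hexagon

Call a hexagon $H$ a *vacancy* if $f$ extends, after modification on a bounded set, to a homeomorphism of the plane with two properties:

* it maps $H$ to the union of the six lattice triangles at a lattice point;
* it maps every other triangle to a lattice triangle.

This holds whenever the edges not interior to $H$ can be assigned sixth roots of unity, agreeing with $f$ far away, so that $H$ is round and every other triangle has three 1-corners. Indeed, such an assignment defines a continuous map that is an orientation-preserving homeomorphism on each face and agrees with $f$ near infinity. It is a branched covering of degree one, and hence a homeomorphism.

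Each corner of a vacancy lies on four outside triangles. Their opposite edges are its *link edges*. Each of the three main diagonals of $H$ continues in both directions along a lattice line, whose edges we call *radial*. In $\Lambda$ one sees that the 24 link edges, the radial edges and the sides of $H$ are all distinct. By (C2) and Lemma 7(b),
$$2k\sum_{\text{link}}u\ge0.59\,(120^\circ-\alpha)^+,\qquad\sum_{\text{radial}}\varepsilon\ge(2-D)^+,\tag{2}$$
for each corner with angle $\alpha$ and each main diagonal with length $D$.

Now let $H$ be a round hexagon for some $\varphi$. It is convex. Let its sides be the vectors $a_1,\dots,a_6$, with deviations $\theta_i$, and put
$$\delta_i=\theta_{i+1}-\theta_i,\qquad\eta_i=\theta_{i+2}-\theta_i,\qquad\omega=\max\theta_i-\min\theta_i<60^\circ.$$
These numbers depend only on the shape of $H$. The probability that $H$ is round is at most $1-\omega/60^\circ$. Put $g(\omega)=(1-\cos\omega)/\omega$, with $g(0)=0$.

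**Lemma 11.** *A round hexagon satisfies*
$$[H]\ge6+\sum\varepsilon_i-g(\omega)\Bigl(\tfrac23\sum|\delta_i|+\tfrac13\sum|\eta_i|\Bigr).\tag{3}$$
*If all triangles outside it are labelled, it is a vacancy, and*
$$2k\sum_{\text{all link}}u\ge0.295\sum|\delta_i|,\qquad2k\sum_{\text{all radial}}u\ge0.144\sum|\eta_i|-\sum\varepsilon_i.\tag{4}$$

*Proof.* Averaging the shoelace formula over the starting vertex gives
$$\operatorname{area}H=\tfrac13\sum\ell_i\ell_{i+1}\sin(60^\circ+\delta_i)+\tfrac16\sum\ell_i\ell_{i+2}\sin(60^\circ-\eta_i).$$
All the sines are positive, and $\ell_i\ell_j\ge1+\varepsilon_i+\varepsilon_j$.

In each of the two sums, the two sines multiplying $\varepsilon_i$ add up to at least $\sqrt3/2$. By concavity it is enough to check this when every $\theta_j$ is $\pm30^\circ$, and then one of the two equals $\sqrt3/2$. This yields the term $\sum\varepsilon_i$.

For $|d|\le\omega$, concavity also gives
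$$\sin(60^\circ+d)\ge\frac{\sqrt3}2+\frac{\sin\omega}{2\omega}\,d-\frac{\sqrt3}2\,g(\omega)|d|.$$
Since $\sum\delta_i=\sum\eta_i=0$, inequality (3) follows.

The angles of $H$ are $120^\circ-\delta_i$, so the link bound follows from (2). For the radial bound, note that
$$|a_i+a_{i+1}+a_{i+2}|\le1+2\cos(60^\circ+\eta_i/2)+\varepsilon_i+\varepsilon_{i+1}+\varepsilon_{i+2},$$
and $2\cos(60^\circ+\eta_i/2)\le1-\frac{\sqrt3}2\eta_i$. Each main diagonal occurs for two values of $i$. Summing gives
$$2\sum_D(2-D)^+\ge\tfrac{\sqrt3}4\sum|\eta_i|-3\sum\varepsilon_i.$$
Now use (2), and $2ku\ge\frac23\varepsilon$ from (C1). ∎

**Lemma 12.** *Suppose that, for some $\varphi$, a round hexagon $H$ contains every hole and all triangles outside it are labelled. Then $\omega>50^\circ$.*

*Proof.* The triangles outside $H$ have total excess at least $2k\sum u$, summed over the edges not belonging to $H$. For clusters lying outside $H$, this is the bound $\sum F\ge0$ of §3. For a triangle whose partner in a two-triangle cluster lies in $H$, use $e(T)\ge p-1\ge kS$.

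So (3) and (4) give
$$E\ge2+\bigl(0.295-\tfrac23g(\omega)\bigr)\sum|\delta_i|+\bigl(0.144-\tfrac13g(\omega)\bigr)\sum|\eta_i|.$$
If $\omega\le50^\circ$, then $g(\omega)<0.41$, so $E\le2$ forces $\omega=0$. Then (3) forces every $\varepsilon_i=0$. Thus $H$ is a regular unit hexagon, and its triangles have circumradius 1. This contradicts saturation. ∎

## 6. Proof of Theorem 2

By (1), there is at most one hole, or there are exactly two and both are pentagons. We exclude each case.

**Case 1: no holes.** Suppose $J\le1$ for some $\varphi$. Deleting the unlabelled edges leaves triangles, closed quadrilaterals, and at most one other polygon, with at most five sides. This contradicts Lemma 8. So $\bar J\ge2$, and (1) gives $\bar U\le1.85/4k<3$.

Choose $\varphi$ with $U\le2$. By Lemma 8, deleting the unlabelled edges leaves two quadrilaterals. The edge set in (R1) and the two edge sets in (R2) are disjoint, as the latter lie on opposite sides of $R_0$. Hence
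$$E\ge0.15+0.63+2\cdot0.618>2.$$

**Case 2: two pentagons.** The total cost is at most $0.328$, so $U=0$ for some $\varphi$. By Lemma 9(c), neither pentagon has adjacent 1-corners. Then (R1) gives cost at least $0.63$, a contradiction.

**Case 3: one heptagon.** The total cost is at most $0.109$, so $U=0$ for some $\varphi$. By Lemma 8 the heptagon has a 1-corner at which every other face is a labelled triangle. By Lemma 9(a) and (b), the six edges there cost at least $0.682(\sqrt2-1)/1.5>0.18$, a contradiction.

**Case 4: one hexagon $H$.** By Lemma 8, $H$ is round whenever $J=0$.

Suppose $U\ge1$ for almost every $\varphi$. Then (1) gives $\bar J\le0.24$. So $H$ is round with probability at least $0.76$, and $\omega\le14.4^\circ$. By (3), $[H]\ge6-6(1-\cos\omega)>5.8$. Every ordinary edge borders a triangle outside $H$, so these triangles have total excess at least $k\sum u=2k\bar U>0.3$. Then $E>2$, a contradiction.

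Hence $U=0$ for some $\varphi$, and then $H$ is round. Its sides cost at least $0.9\sum\varepsilon_i$, so (1) and (4) give
$$0.636\ge0.295\sum|\delta_i|+0.129\sum|\eta_i|.$$
Clearly $\sum|\delta_i|\ge2\omega$. The pairs $\{i,i+1\}$ and $\{i,i+2\}$ form the octahedral graph, in which every cut has at least four edges. Integrating over the level sets of $\theta$ gives $\sum|\delta_i|+\sum|\eta_i|\ge4\omega$.

Therefore $0.636\ge0.848\,\omega$, so $\omega<43^\circ$. This contradicts Lemma 12.

**Case 5: one pentagon.** By Lemma 8, $J\ge1$ and $U\ge1$ for almost every $\varphi$. So (1) gives
$$\text{total cost}\le2-0.836-0.075=1.089.\tag{5}$$
Hence $\bar U\le1.76$, and $U=1$ with probability at least $0.24$.

*Case 5a: whenever $U=1$, the unlabelled edge is a side of the pentagon.* Attach the triangle across that side. By Lemma 8 this gives a round hexagon $H$, which is a vacancy.

The new vertex of $H$ has degree five and is adjacent to just two vertices of the pentagon. Every other vertex off the pentagon has degree six. So $H$ is the same hexagon for all these $\varphi$. It is round with probability at least $0.24$, which gives $\omega\le45.6^\circ$. This contradicts Lemma 12.

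*Case 5b: for some $\varphi$ with $U=1$, the unlabelled edge is not a side of the pentagon.* It is then the diagonal of a labelled quadrilateral, and §5.2 applies. By symmetry, let this quadrilateral lie between $R_{-1}$ and $R_0$.

Since $0.63+0.618>1.089$, the edge sets in (R1) and (R2) must overlap. So the virtual edge $PP'$ lies on $R_0$, and the vertex $M$ that it cuts off is adjacent to $Z$ on $R_{-1}$. The unique neighbour of $Z$ on $R_0$ is then an end of the virtual edge, say $P$. Write the pentagon as $M,P',Q',Q,P$ in cyclic order. Attach the triangle $ZMP$ to obtain the hexagon
$$H=(Z,M,P',Q',Q,P).$$

This hexagon is a vacancy. To see this, divide the quadrilateral by its diagonal. The triangles between $R_{-1}$ and $R_0$ now point alternately up and down, except that the two at $Z$ both point up. Removing $ZMP$ and $PMP'$ leaves two alternating half-strips. Label their slanted edges as in $\Lambda$, and keep all other labels. Then $H$ is round and every other triangle has three 1-corners, as §5.3 requires.

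The edge that was unlabelled is a side or a link edge of $H$. So every radial edge is shorter than $\sqrt3$, and (C1) applies to it.

Let $\alpha_M,\alpha_P\in[60^\circ,180^\circ)$ be the angles of the pentagon at $M$ and $P$, and put $\beta=\alpha_M+\alpha_P-180^\circ$. Let $\ell=|MP|$ and $x=\ell^2-1\in[0,1]$. We add the costs of three disjoint sets of edges.

1. The five edges opposite $Z$ include the side $MP$ of the hole. They cost at least $0.618+0.15x$.

2. The angles at $P',Q',Q$ sum to $360^\circ-\beta$. By (2), their link edges cost at least $0.59\beta^+$.

3. The function $\alpha\mapsto\sqrt{1+\ell^2-2\ell\cos\alpha}$ is concave on $[60^\circ,180^\circ]$, since $\ell\cos\alpha\le1$ there. Its slope at $90^\circ$ is at most $\sqrt{2/3}<0.817$. So the main diagonals $PP'$ and $MQ$ satisfy
$$|PP'|+|MQ|\le2\sqrt{2+x}+0.817\beta^++\varepsilon(MP')+\varepsilon(PQ).$$
By (2) and (C1), their radial edges, together with $MP'$ and $PQ$, cost at least
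$$0.682\bigl(4-2\sqrt{2+x}-0.817\beta^+\bigr).$$

Since $0.682\cdot0.817<0.59$, the total cost is at least
$$0.618+0.15x+0.682\bigl(4-2\sqrt{2+x}\bigr).$$
This decreases in $x$ and exceeds $1.13$ at $x=1$, contradicting (5).

This proves Theorem 2, and with it Theorem 1. ∎

## 7. Flat tori

A triangulation of a torus with $n$ vertices has $2n$ triangles. So the excess of a packing on a torus is $E=[\text{torus}]-2n$, and its density is
$$\frac{n}{n+E/2}\cdot\frac\pi{\sqrt{12}}.$$
The hypothesis of Theorem 3 says that $E\le2$.

**Proof of Theorem 3.** If the packing is not saturated, saturate it. Each added point lowers $E$ by 2. So exactly one point is added, and the result is hexagonal.

It remains to treat saturated packings. Suppose there is a sequence of them with $E\le2$, on tori whose shortest closed geodesics tend to infinity, each having a Delaunay edge longer than $1+\eta$. Lift them to the plane with an end of that edge at the origin. A subsequence converges locally to a packing $X$ with a Delaunay triangulation. Its circumradii are at most 1, its excess is at most 2 by Fatou's lemma, and it is not congruent to $\Lambda$.

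By Theorem 2, $X$ is not saturated. Inserting a point changes finitely many triangles, keeps all circumradii at most 1, and lowers the excess by 2. Triangles with circumradius at most 1 still have $e\ge0$. So one insertion gives a saturated packing of excess zero. Thus $X$ is a copy of $\Lambda$ with one point removed.

Far along the sequence, the packing therefore contains a hexagon $H$ close to the regular unit hexagon, surrounded by nearly unit equilateral triangles arranged as in $\Lambda$. Inequality (3) and the link bound in (4) are local, so they apply. Using $\sum|\eta_i|\le2\sum|\delta_i|$, we get
$$E\ge2+\sum\varepsilon_i+\bigl(0.295-\tfrac43g(\omega)\bigr)\sum|\delta_i|.$$
Since $\omega\to0$ and $E\le2$, the hexagon $H$ is eventually a regular unit hexagon. This contradicts saturation. ∎

**Proof of Corollary 4.** Scale the disks to diameter 1, and suppose $E\le2$. The period lattice is $\Pi=s\Lambda$ or $\Pi=s\mathbb Z[i]$, with $s^2$ comparable to $n$. For large $n$, Theorem 3 applies with a fixed small $\eta$. In its first alternative, $E=2$.

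In its second alternative every vertex has degree six. So there is an orientation-preserving piecewise affine homeomorphism $f$ from the lifted triangulation onto that of $\Lambda$. Periods act on $\Lambda$ by orientation-preserving isometries without fixed points in the plane, that is, by translations. Hence
$$f(z+\lambda)=f(z)+A\lambda\quad(\lambda\in\Pi),\qquad Az=\alpha z+\beta\bar z,$$
where $A\Pi$ has index $n$ in $\Lambda$.

The numbers $\alpha$ and $\beta$ are the means of $\partial f/\partial z$ and $\partial f/\partial\bar z$ over the torus. On a nearly unit equilateral triangle, $|\partial f/\partial\bar z|\le C\,e(T)$. Therefore
$$|\alpha|\le C,\qquad|\beta|\le CE/n.$$

(a) The lattice vector $A(s\zeta)-\zeta A(s)=-i\sqrt3\,\beta s$ has length $O(n^{-1/2})$. For large $n$ it vanishes, so $\beta=0$. Then $n=|\alpha s|^2$ with $\alpha s\in\Lambda$, which means that $n$ has the form $a^2+ab+b^2$. For all other large $n$, only the first alternative can occur.

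(b) Put $p=A(s)$ and $q=A(is)$. Since $i\notin\mathbb Q(\zeta)$, the element $p^2+q^2$ of $\Lambda$ is nonzero. Hence
$$1\le|q-ip|\,|q+ip|=4s^2|\alpha||\beta|\le C'E.$$
So $E$ is bounded below by a positive constant for all large $n$. For each remaining $n$, the maximal density is attained, and it is less than $\pi/\sqrt{12}$ because $\Lambda$ has no square sublattice. ∎
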